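\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\H}{\mathscr{H}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\dd}{\mathsf{d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The $1/2$-conjecture fails in higher dimensions]{Besicovitch's $1/2$-conjecture fails in dimensions two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set of finite $\H^n$ measure is $n$-rectifiable if its lower density is close enough to $1$ almost everywhere. Besicovitch conjectured that for $n=1$ the critical value is $1/2$, and the generalized $1/2$-problem asks the same for all $n$. We answer it negatively in Euclidean space, for every $n\ge2$ and in every codimension: there is a purely $n$-unrectifiable compact set in $\R^{n+1}$ with lower density at least $0.501$ almost everywhere. For large $n$ we obtain lower density above $7/10$, which is known to be impossible for $n=1$.
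\end{abstract}

\maketitle

\section{Introduction}

Let $1\le n<d$ be integers, and let $E\subset\R^d$ be a Borel set with $\H^n(E)<\infty$. The set $E$ is \emph{$n$-rectifiable} if countably many Lipschitz images of $\R^n$ cover $\H^n$-almost all of it. It is \emph{purely $n$-unrectifiable} if it meets each such image in an $\H^n$-null set. We define $\H^n$ using the sums $\sum_i(\diam A_i)^n$, so that the \emph{lower density}
\begin{equation*}
\Theta^n_*(E,x)=\liminf_{r\to0}\frac{\H^n(E\cap B(x,r))}{(2r)^n}
\end{equation*}
of an $n$-plane equals $1$.

The oldest criterion for rectifiability says that $E$ is $n$-rectifiable if and only if $\Theta^n_*(E,x)=1$ for $\H^n$-a.e.\ $x\in E$. It is due to Besicovitch \cite{Bes28}, Marstrand \cite{Mar61} and Mattila \cite{Mat75}. This paper concerns the question of how far the value $1$ can be lowered.

\subsection{The Besicovitch constants}
Denote by $\sigma_n(\R^d)$ the infimum of those $\sigma$ for which every Borel set $E\subset\R^d$ satisfying
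\begin{equation*}
\H^n(E)<\infty\quad\text{and}\quad\Theta^n_*(E,x)\ge\sigma\quad\text{for $\H^n$-a.e. }x\in E
\end{equation*}
is $n$-rectifiable.

Besicovitch \cite{Bes28,Bes38} showed that $\sigma_1(\R^2)\le3/4$. He also described an example, analysed by Dickinson \cite{Dic39}, which gives $\sigma_1(\R^2)\ge1/2$, and he conjectured that $1/2$ is the true value. The upper bound was improved by Preiss and Ti\v{s}er \cite{PT92}, and more recently as follows.

\begin{theorem}[\cite{DGMV24}]\label{thm:DGMV}
For every $d\ge2$ we have $\sigma_1(\R^d)\le7/10$.
\end{theorem}

For $n\ge2$ it is known that $\sigma_n(\R^d)<1$, see \cite{Mar61,Mat75,Pre87}. Whether $1/2$ is the right constant for all $n$ is the generalized Besicovitch $1/2$-problem, see \cite{PT92}. In non-Euclidean metric spaces the answer can be negative, by an example of Schechter \cite{Sch02} with $n=2$. In Euclidean space, Capdevila \cite{Cap26} has recently carried Besicovitch's example over to all dimensions. To our knowledge, no lower bound exceeding $1/2$ was available for any $n$ and $d$.

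Our main result gives such a bound in all cases with $n\ge2$. Let
\begin{equation}\label{eq:defK}
C=\Big\{\sum_{j\ge0}\varepsilon_j4^{-j}:\varepsilon_j\in\{0,1\}\Big\},\qquad K=C\times\tfrac12C\subset\R^2.
\end{equation}

\begin{theorem}\label{thm:main}
Let $n\ge2$. The compact set $E=K\times[0,1]^{n-1}\subset\R^{n+1}$ is purely $n$-unrectifiable, it satisfies $0<\H^n(E)<\infty$, and
\begin{equation*}
\Theta^n_*(E,x)\ge0.501\qquad\text{for $\H^n$-a.e. }x\in E.
\end{equation*}
In particular, $\sigma_n(\R^d)>1/2$ whenever $2\le n<d$.
\end{theorem}

In high dimensions the conjectured value is wrong by a wide margin.

\begin{theorem}\label{thm:high}
There exists $n_0$ such that $\sigma_n(\R^d)>7/10$ for all $n\ge n_0$ and $d\ge n+11$.
\end{theorem}

Together with Theorem \ref{thm:DGMV}, this shows that the threshold depends on $n$, whatever its value for $n=1$ turns out to be.

\begin{cor}
If $n\ge n_0$ and $d\ge n+11$, then $\sigma_n(\R^d)>\sigma_1(\R^d)$.
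\end{cor}

\begin{remark}
In codimension one the margin is small, and the proof of Theorem \ref{thm:main} involves two short tables of square roots. The failure of the conjecture does not depend on them. Section \ref{sec:model} gives a separate short proof that $\sigma_n(\R^d)\ge0.507$ for $n\ge2$ and $d\ge n+5$.
\end{remark}

\begin{remark}
Here is an informal explanation. In a well separated Cantor set, a set of diameter $r$ can be as heavy as a ball of radius $r$. This costs a factor $2$ in the density. In the product of the Cantor set with $\R^m$, a competitor pays for its extent along the Cantor set by becoming thinner in the flat directions. As $m\to\infty$, the factor $2$ drops to about $\sqrt2$. The argument needs $m\ge1$, and it says nothing about Besicovitch's original conjecture for $n=1$. We also do not determine $\sigma_n(\R^d)$ for any $n$.
\end{remark}

\subsection{Flatness coefficients}
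A second family of criteria is based on square functions. Tolsa \cite{Tol12} introduced the numbers $\alpha_{\mu,2}(x,r)$, which measure the Wasserstein distance $W_2$ between $\mu$ and flat measures in $B(x,r)$. D\k{a}browski \cite{Dab19a,Dab19b} proved that a Radon measure $\mu$ is $n$-rectifiable if and only if
\begin{equation*}
\int_0^1\alpha_{\mu,2}(x,r)^2\,\frac{dr}r<\infty\qquad\text{for $\mu$-a.e. }x,
\end{equation*}
with no assumption on densities. For related results involving Jones' $\beta_2$ numbers or differences of densities, see \cite{Tol15,AT15,TT15}.

These criteria ask for summability over scales, while the density criterion asks for one inequality at each scale. Our example shows that lower density above $1/2$ gives no flatness at any scale. Indeed, the set $E$ of Theorem \ref{thm:main} is Ahlfors regular. Each ball of radius $r\le1$ centered on $K$ contains a similar copy of $K$ with diameter comparable to $r$, and $K$ does not lie on a line. Hence the $\beta_2$ numbers of $\H^n|_E$ are bounded away from zero at all scales $r\le1$, and by \cite[Lemma 3.1]{Dab19a} so are the $\alpha_2$ numbers.

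\subsection{Reduction of Theorem \ref{thm:main} and Organization of the Paper}
We will not compute $\H^n|_E$. Instead, we call a Borel measure $\mu$ on a metric space \emph{$(\kappa,\lambda)$-admissible in dimension $n$} if
\begin{align}
\mu(A)&\le\kappa\,(\diam A)^n&&\text{for all compact sets }A,\label{eq:upper}\\
\mu(B(x,r))&\ge\lambda\,(2r)^n&&\text{for all }x\in\supp\mu,\ 0<r\le1.\label{eq:lower}
\end{align}
Let $\nu_K$ be the probability measure on $K$ under which all the digits in \eqref{eq:defK} are independent and fair.

\begin{lemma}\label{lem:main}
The measure $\nu_K\times\Leb^1$ on $\R^3$ is $(3/7,\,0.859/4)$-admissible in dimension $2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main} using Lemma \ref{lem:main}]
Multiplying an admissible measure by $\Leb^1$ preserves the ratio $\lambda/\kappa$ (Lemma \ref{lem:addline}). Thus $\nu_K\times\Leb^{n-1}$ is admissible in dimension $n$ with
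\begin{equation*}
\frac\lambda\kappa=\frac{0.859}{4}\cdot\frac73>0.501.
\end{equation*}
Lemma \ref{lem:toset} now gives all the stated properties of $E$.
\end{proof}

The two lemmas just quoted are proved in Section \ref{sec:prelim}. In Section \ref{sec:model} we study a model Cantor set in Hilbert space, for which the estimates are very simple, and we move it to Euclidean space. Sections \ref{sec:upper} and \ref{sec:lower} contain the two halves of Lemma \ref{lem:main}. Theorem \ref{thm:high} is proved in Section \ref{sec:high}.

Some ingredients are borrowed. That Hausdorff measure on a cylinder need not be the product measure goes back to Besicovitch and Moran \cite{BM45} and Freilich \cite{Fre65}. Cantor sets like our model are the usual examples showing that Preiss' theorem \cite{Pre87} fails in Hilbert space. The induction in Lemma \ref{lem:tensor} follows the proof of the four functions theorem \cite{AD78}.

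\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Balls are closed. We write $\Leb^m$ for Lebesgue measure on $\R^m$, $\omega_m$ for the volume of the unit ball, and $t_+=\max(t,0)$. If $(M,\dd)$ is a metric space, then $M\times\R^m$ carries the metric $(\dd(y,y')^2+|s-s'|^2)^{1/2}$.

\subsection{Sections}
Let $A\subset M\times\R^m$ be compact. We always denote by $D$ its diameter and by $S$ its projection to $M$. For $y\in M$ set $A_y=\{s:(y,s)\in A\}$, and define $h(y)\ge0$ by $\Leb^m(A_y)=\omega_mh(y)^m$. Then $h$ vanishes outside $S$, and for any measure $\nu$ on $M$
\begin{equation}\label{eq:fubini}
(\nu\times\Leb^m)(A)=\omega_m\int h^m\,d\nu.
\end{equation}

\begin{lemma}\label{lem:sections}
For all $y,y'\in S$ we have $\dd(y,y')\le D$ and
\begin{equation}\label{eq:pair}
h(y)+h(y')\le\sqrt{D^2-\dd(y,y')^2}.
\end{equation}
In particular, $h\le D/2$.
\end{lemma}

\begin{proof}
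The set $A_y-A_{y'}$ lies in the ball of radius $\sqrt{D^2-\dd(y,y')^2}$ around $0$. By the Brunn--Minkowski inequality, its measure is at least $\omega_m(h(y)+h(y'))^m$.
\end{proof}

For $m=1$ we will estimate \eqref{eq:fubini} by integrating \eqref{eq:pair} against a transport plan from $\nu$ to itself. Some care is needed, because \eqref{eq:pair} holds only when both points belong to $S$.

\subsection{Admissible measures}

\begin{lemma}\label{lem:addline}
If $\mu$ is $(\kappa,\lambda)$-admissible in dimension $n$, then $\mu\times\Leb^1$ is $(c_n\kappa,c_n\lambda)$-admissible in dimension $n+1$, where $c_n=\int_0^1(1-s^2)^{n/2}\,ds$.
\end{lemma}

\begin{proof}
Let $A$ be compact. By \eqref{eq:pair}, the set $\{2h>s\}$ has diameter at most $\sqrt{D^2-s^2}$. Hence
\begin{equation*}
(\mu\times\Leb^1)(A)=\int_0^D\mu(\{2h>s\})\,ds\le\kappa\int_0^D(D^2-s^2)^{n/2}\,ds=c_n\kappa D^{n+1}.
\end{equation*}
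A ball of radius $r\le1$ centered on the support has measure at least
\begin{equation*}
\int_{-r}^r\lambda2^n(r^2-s^2)^{n/2}\,ds=c_n\lambda(2r)^{n+1}.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lem:toset}
Let $\nu$ be a probability measure with compact support $F\subset\R^k$, and suppose that the projection of $F$ to each coordinate axis is $\Leb^1$-null. If $\mu=\nu\times\Leb^{n-1}$ is $(\kappa,\lambda)$-admissible in dimension $n$, with $\lambda>0$, then $E=F\times[0,1]^{n-1}$ is purely $n$-unrectifiable, $0<\H^n(E)<\infty$, and $\Theta^n_*(E,x)\ge\lambda/\kappa$ for $\H^n$-a.e.\ $x\in E$.
\end{lemma}

\begin{proof}
By \eqref{eq:upper} and the definition of Hausdorff measure, $\H^n(U)\ge\mu(U)/\kappa$ for all Borel sets $U$. By \eqref{eq:lower} and \cite[Theorem 6.9]{Mat95}, $\H^n(U)$ is at most a constant multiple of $\mu(U)$ for $U\subset\supp\mu$. Thus $0<\H^n(E)<\infty$, and $\H^n$-a.e.\ $x\in E$ lies in $F\times(0,1)^{n-1}$. For such $x$ and small $r$,
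\begin{equation*}
\H^n(E\cap B(x,r))\ge\kappa^{-1}\mu(B(x,r))\ge\frac\lambda\kappa(2r)^n.
\end{equation*}

Every coordinate $n$-plane of $\R^{k+n-1}$ contains one of the first $k$ axes, so the projection of $E$ to it is null. By the area formula, an $n$-rectifiable set of positive measure has a projection of positive measure to some coordinate $n$-plane. Hence $E$ is purely $n$-unrectifiable.
\end{proof}

\section{A Model Example}\label{sec:model}

Let $\Omega$ be the set of sequences $y=(y_j)_{j\ge0}$ with $y_j\in\{0,1\}$. Equip it with the coin-tossing measure $\nu$ and the metric
\begin{equation*}
\dd(y,y')^2=\sum_{j\ge0}4^{-j}|y_j-y_j'|.
\end{equation*}
Flipping any set of digits is a measure preserving isometry, so all points of $\Omega$ look alike. The two \emph{halves} $\{y_0=0\}$ and $\{y_0=1\}$ are copies of $\Omega$ scaled by $1/2$. Each has measure $1/2$.

\begin{lemma}\label{lem:model}
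The measure $\mu=\nu\times\Leb^1$ on $\Omega\times\R$ is $(\sqrt3/4,\lambda_0/4)$-admissible in dimension $2$, where $\lambda_0=\frac12(1+\sqrt{2/3})$.
\end{lemma}

\begin{proof}
We begin with \eqref{eq:upper}. Let $A$ be compact, and put $t=D^2$. If $S$ has at most one point, then $\mu(A)=0$. If $S$ lies in one half, we may dilate by $2$, which multiplies both $\mu(A)$ and $t$ by $4$. After finitely many dilations $S$ meets both halves, and so $t\ge1$.

Let $\bar y$ be obtained from $y$ by flipping all the digits. Then $\dd(y,\bar y)^2=4/3$, and by \eqref{eq:fubini}
\begin{equation*}
\mu(A)=\int\big(h(y)+h(\bar y)\big)\,d\nu(y).
\end{equation*}
If $t\ge4/3$, the integrand is at most $\max(\sqrt{t-4/3},\sqrt t/2)\le\frac{\sqrt3}4t$. If $t<4/3$, then at most one of $y,\bar y$ lies in $S$. Every point of $S$ is at distance at least $1$ from some other point of $S$. Therefore the integrand is at most $\sqrt{t-1}\le\frac{\sqrt3}4t$.

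We turn to \eqref{eq:lower}. Put $X=\sum_{j\ge1}y_j4^{-j}$ and $F(\rho)=\int\sqrt{(\rho-X)_+}\,d\nu$. Every ball of radius $\sqrt\rho$ has measure
\begin{equation*}
L(\rho)=F(\rho)+F(\rho-1),
\end{equation*}
and self-similarity gives $L(\rho)=F(\rho)=L(4\rho)/4$ for $\rho\le1$. Let $\lambda_1$ be the infimum of $L(\rho)/\rho$ over $(0,4]$. It is attained in $[1,4]$. Since $L$ is concave on $[2,4]$ and $L(4)/4=L(1)$, it is attained at some $\rho\in[1,2]$. Then
\begin{equation*}
\lambda_1\rho=F(\rho)+F(\rho-1)\ge F(1)+\lambda_1(\rho-1),
\end{equation*}
so that $\lambda_1\ge F(1)$. Finally, $X$ takes values in $[0,1/3]$ and has mean $1/6$. Concavity of the square root gives $F(1)\ge\lambda_0$.
\end{proof}

To pass to Euclidean space, we use the coordinate axes cyclically. For $k\ge2$ let $e_0,\dots,e_{k-1}$ be the standard basis of $\R^k$, and set
\begin{equation*}
\Phi_k(y)=(1-2^{-k})\sum_{j\ge0}y_j2^{-j}e_{j\bmod k},\qquad\theta_k=1-2^{1-k}-4^{-k}.
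\end{equation*}
The coordinate projections of $\Phi_k(\Omega)$ are null Cantor sets. The set $K$ is a dilate of $\Phi_2(\Omega)$.

\begin{lemma}\label{lem:embed}
If $\nu\times\Leb^m$ is $(\kappa,\lambda)$-admissible in dimension $m+1$, then $(\Phi_k)_*\nu\times\Leb^m$ is $(\kappa/\theta_k,\lambda)$-admissible in dimension $m+1$.
\end{lemma}

\begin{proof}
Write $\varrho=2^{-k}$ and $\theta=\theta_k$. If $\delta_i\in\{-1,0,1\}$ and $\delta_0\ne0$, then
\begin{equation*}
1-2\varrho\le(1-\varrho)\Big|\sum_{i\ge0}\delta_i\varrho^i\Big|\le1\le\Big(\sum_{i\ge0}\delta_i^2\varrho^{2i}\Big)^{1/2}\le\frac1{1-\varrho^2}.
\end{equation*}
Applying this in each coordinate, starting from the first digit where $y$ and $y'$ differ, we get
\begin{equation*}
\theta\,\dd(y,y')\le|\Phi_k(y)-\Phi_k(y')|\le\dd(y,y').
\end{equation*}
The second inequality shows that \eqref{eq:lower} is inherited. If $A\subset\R^k\times\R^m$ has diameter $D$, then the first inequality shows that
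\begin{equation*}
A'=\{(y,s/\theta):(\Phi_k(y),s)\in A\}
\end{equation*}
has diameter at most $D/\theta$. The measure of $A$ is $\theta^m(\nu\times\Leb^m)(A')\le\kappa D^{m+1}/\theta$.
\end{proof}

Since $\theta_6\lambda_0/\sqrt3>0.507$, Lemmas \ref{lem:model}, \ref{lem:embed}, \ref{lem:addline} and \ref{lem:toset} yield the following.

\begin{cor}
For $n\ge2$ and $d\ge n+5$ we have $\sigma_n(\R^d)\ge0.507$.
\end{cor}

\section{Sets of Given Diameter in $\R^3$}\label{sec:upper}

The distortion of $\Phi_2$ is too large for Lemma \ref{lem:embed} to be useful, so we treat $K$ directly. From now until the end of Section \ref{sec:lower}, $\mu=\nu_K\times\Leb^1$. In this section we fix a compact set $A\subset K\times\R$, put $t=D^2$, and prove that
\begin{equation}\label{eq:goal}
\mu(A)\le\tfrac37t.
\end{equation}

The left half $\frac14C\times\frac12C$ of $K$ is the image of $K$ under $(a,b)\mapsto(b/2,a/2)$, and the right half is a translate of it. As in Lemma \ref{lem:model}, we may therefore assume that $S$ meets both halves.

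\subsection{Groups of eight points}
Translate $K$ so that its center is the origin. It splits into four \emph{quarters} $Q_1,\dots,Q_4$, each of measure $1/4$, whose first coordinates lie respectively in
\begin{equation*}
[-\tfrac23,-\tfrac7{12}],\qquad[-\tfrac5{12},-\tfrac13],\qquad[\tfrac13,\tfrac5{12}],\qquad[\tfrac7{12},\tfrac23].
\end{equation*}
Using independent fair signs, define independent random variables
\begin{equation*}
w=\sum_{j\ge2}\pm4^{-j},\qquad v=\frac12+\frac12\sum_{j\ge1}\pm4^{-j}.
\end{equation*}
The variable $w$ lies in each of $[-\frac1{12},-\frac1{24}]$ and $[\frac1{24},\frac1{12}]$ with probability $1/2$. The variable $v$ lies in each of $[\frac13,\frac5{12}]$ and $[\frac7{12},\frac23]$ with probability $1/2$. Moreover,
\begin{equation*}
\E w=0,\qquad\E w^2=\tfrac1{240},\qquad\E v^2=\tfrac4{15}.
\end{equation*}
Consider the eight points $y_i^\pm=(a_i,\pm v/2)\in Q_i$, where
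\begin{equation*}
a_4=-a_1=\tfrac58+\tfrac w2,\qquad a_3=-a_2=\tfrac38+\tfrac w2.
\end{equation*}
A point chosen uniformly among them has distribution $\nu_K$. Thus \eqref{eq:fubini} reads
\begin{equation}\label{eq:eight}
\mu(A)=\frac14\,\E\sum_{i,\pm}h(y_i^\pm).
\end{equation}
The squared distances that we need are
\begin{align*}
X&=|y_1^\pm-y_4^\mp|^2=(\tfrac54+w)^2+v^2,\\
Y&=|y_1^\pm-y_3^\mp|^2=|y_2^\pm-y_4^\mp|^2=(1+w)^2+v^2,\\
Z&=|y_2^\pm-y_3^\mp|^2=(\tfrac34+w)^2+v^2.
\end{align*}
Note that $\E X=11/6$, $\E Z=5/6$, and $Y\le233/144$.

\begin{lemma}\label{lem:psi}
We have $\mu(A)\le\frac12\E\psi$, where
\begin{equation*}
\psi=\max\Big\{\sqrt{t-X}+\sqrt{t-Z},\ \ \sqrt{t-Y}+\tfrac12\sqrt t,\ \ \sqrt{t-\tfrac1{16}}\Big\},
\end{equation*}
and an entry containing the root of a negative number is omitted.
\end{lemma}

\begin{proof}
Consider the sum of $h$ over $y_1^+,y_2^+,y_3^-,y_4^-$, and apply Lemma \ref{lem:sections}. If all four points lie in $S$, we pair $y_1^+$ with $y_4^-$ and $y_2^+$ with $y_3^-$. This bounds the sum by the first entry. If exactly three lie in $S$, then two of them are at squared distance $Y$, and we get the second entry. If exactly two lie in $S$, they are at distance at least $1/4$, and we get the third entry. The third entry also dominates $\frac12\sqrt t$, since $t\ge4/9$. So the sum is always at most $\psi$.

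The same holds for the other four points, and we conclude by \eqref{eq:eight}.
\end{proof}

We split the proof of \eqref{eq:goal} into three ranges of $t$.

\subsection{Large diameters}

\begin{lemma}
If $t\ge2$, then \eqref{eq:goal} holds.
\end{lemma}

\begin{proof}
Let $\xi=\frac12X+\frac5{14}Z-\frac{17}{14}$, so that $\E\xi=0$. It suffices to show that each entry of $\psi$ is at most $\frac67t-\xi$.

For the first entry, the inequalities $\sqrt x\le\frac12x+\frac12$ and $\sqrt x\le\frac5{14}x+\frac7{10}$ give
\begin{equation*}
\sqrt{t-X}+\sqrt{t-Z}\le\tfrac67t-\xi-\tfrac{17}{14}+\tfrac65\le\tfrac67t-\xi.
\end{equation*}

Next, $X=Y+\frac12(1+w)+\frac1{16}$ and $Z=Y-\frac12(1+w)+\frac1{16}$. Since $1+w\le13/12$,
\begin{equation}\label{eq:xi}
\xi=\tfrac67Y+\tfrac1{14}(1+w)+\tfrac3{56}-\tfrac{17}{14}\le\tfrac67Y-\tfrac{13}{12}\le\tfrac{17}{56}.
\end{equation}
Put $G=\sqrt{t-Y}$. Using $\frac12\sqrt t\le\frac16t+\frac38$ and $Y<1.62$, we bound the second entry by $G+\frac16G^2+0.645$. On the other hand, \eqref{eq:xi} gives $\frac67t-\xi\ge\frac67G^2+\frac{13}{12}$. The difference of these two expressions is at least $\frac{29}{42}G^2-G+0.43$. This quadratic has negative discriminant, so it is positive.

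Finally, $\sqrt{t-1/16}\le\frac67t-\frac{17}{56}$ holds at $t=2$, where it reads $1.391\ldots\le1.410\ldots$. It persists for larger $t$ by comparing derivatives. By \eqref{eq:xi}, this takes care of the third entry.
\end{proof}

\subsection{Intermediate diameters}

\begin{lemma}
If $49/36\le t\le2$, then \eqref{eq:goal} holds.
\end{lemma}

\begin{proof}
Write $\tau=t-49/36$. We distinguish three events.
\begin{itemize}
\item[(1)] $w<0$ and $v<1/2$. This has probability $1/4$, and on it $X\ge1.47$, $Y\ge0.95$, $Z\ge0.55$.
\item[(2)] Exactly one of $w>0$ and $v>1/2$ holds. This has probability $1/2$, and on it $X\ge1.7$, $Y\ge1.18$, $Z\ge0.73$.
\item[(3)] $w>0$ and $v>1/2$. This has probability $1/4$, and on it $X>2$, $Y\ge1.42$. In particular, the first entry of $\psi$ is omitted.
\end{itemize}
We claim that $\psi\le\Lambda_i$ on event $(i)$, where
\begin{equation*}
\Lambda_1=1.24+1.1\tau,\qquad\Lambda_2=1.14+0.86\tau,\qquad\Lambda_3=1.14+0.55\tau.
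\end{equation*}
Each entry of $\psi$ is at most one of the concave functions $f$ below, and $f$ lies under its tangent line at $t_0$.
\begin{equation*}
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|c|c|c}
\text{event}&f(t)&t_0&f(t_0)\le&f'(t_0)\approx\\\hline
\text{all}&\sqrt{t-1/16}&49/36&1.1396&0.439\\
(1)&\sqrt{t-1.47}+\sqrt{t-0.55}&2&1.9322&1.102\\
(1)&\sqrt{t-0.95}+\frac12\sqrt t&49/36&1.2246&0.994\\
(2)&\sqrt{t-1.7}+\sqrt{t-0.73}&2&1.6747&1.357\\
(2)&\sqrt{t-1.18}+\frac12\sqrt t&1.8&1.4583&0.821\\
(3)&\sqrt{t-1.42}+\frac12\sqrt t&2&1.4687&0.833
\end{array}
\end{equation*}
When $t_0=49/36$, the tangent line starts below $\Lambda_i$ and has a smaller slope. When $t_0=2$, it ends below $\Lambda_i$ and has a larger slope; note that at $t=2$ the values of $\Lambda_1,\Lambda_2,\Lambda_3$ exceed $1.942$, $1.689$, $1.491$. When $t_0=1.8$, the tangent line is below $1.1$ at $\tau=0$ and has slope less than $0.86$. This proves the claim. Hence
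\begin{equation*}
\E\psi\le\tfrac14(\Lambda_1+2\Lambda_2+\Lambda_3)=1.165+0.8425\,\tau\le\tfrac76+\tfrac67\tau=\tfrac67t,
\end{equation*}
and Lemma \ref{lem:psi} applies.
\end{proof}

\subsection{Small diameters}

\begin{lemma}
If $t<49/36$, then \eqref{eq:goal} holds.
\end{lemma}

\begin{proof}
The quarters $Q_1$ and $Q_4$ are at distance $7/6>D$. By symmetry we may assume that $S$ misses $Q_4$. Since $S$ meets both halves, it meets $Q_3$. Set $H_i=\sup_{Q_i}h$.

Suppose first that $S$ misses $Q_1$. Then it meets $Q_2$, which is at distance $2/3$ from $Q_3$. By \eqref{eq:pair} and \eqref{eq:eight},
\begin{equation*}
\mu(A)\le\tfrac12(H_2+H_3)\le\tfrac12\sqrt{t-\tfrac49}\le\tfrac38t.
\end{equation*}

From now on assume that $S$ meets $Q_1$. This quarter is at distance $11/12$ from $Q_3$, so $t\ge121/144$. In particular $\frac12\sqrt t\le\sqrt{t-v^2}$. Therefore
\begin{equation*}
h(y_2^+)+h(y_2^-)\le\sqrt{t-v^2},
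\end{equation*}
whether or not both points lie in $S$. Let $\Sigma$ be the sum of $h$ over the four points $y_1^\pm,y_3^\pm$. By \eqref{eq:eight} and Jensen's inequality,
\begin{equation}\label{eq:Sigma}
4\mu(A)\le\E\Sigma+\sqrt{t-\tfrac4{15}}.
\end{equation}

\emph{The case $t\le1$.} We have $\Sigma\le2(H_1+H_3)\le2\sqrt{t-121/144}$. The concave function $2\sqrt{t-121/144}+\sqrt{t-4/15}$ is less than $1.66$ at $t=1$, and its derivative there exceeds $12/7$. So it is at most $\frac{12}7t$ for $t\le1$, and \eqref{eq:goal} follows from \eqref{eq:Sigma}.

\emph{The case $1<t<49/36$.} Any two of the points $y_1^\pm,y_3^\pm$ are at distance at least $v$. If at most two of them lie in $S$, then $\Sigma\le\sqrt{t-v^2}$. Otherwise we pair $y_1^\pm$ with $y_3^\mp$ whenever both lie in $S$, and obtain
\begin{equation*}
\Sigma\le G+\max(G,\tfrac12\sqrt t),\qquad\text{where }G=\sqrt{t-v^2-\tfrac{121}{144}}.
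\end{equation*}
The difference between this bound and $\sqrt{t-v^2}$ decreases with $v^2$, and $v^2\ge1/9$. Thus in both situations $\Sigma\le\sqrt{t-v^2}+e(t)_+$, where
\begin{equation*}
e(t)=\sqrt{t-\tfrac{137}{144}}+\max\Big(\sqrt{t-\tfrac{137}{144}},\ \tfrac12\sqrt t\Big)-\sqrt{t-\tfrac19}.
\end{equation*}
By \eqref{eq:Sigma} and Jensen's inequality, it remains to check that
\begin{equation*}
e(t)_+\le b(t):=\tfrac{12}7t-2\sqrt{t-\tfrac4{15}}.
\end{equation*}
Both $e$ and $b$ are increasing on $[1,49/36]$, so this follows from
\begin{equation*}
e(1.18)<0<b(1),\qquad e(1.28)<0.1<b(1.18),\qquad e(\tfrac{49}{36})<0.17<b(1.28).
\end{equation*}
To four decimal places, the three values of $e$ are $-0.0126$, $0.0653$, $0.1622$, and the three values of $b$ are $0.0016$, $0.1115$, $0.1810$.
\end{proof}

This completes the proof of \eqref{eq:goal}.

\section{Balls in $\R^3$}\label{sec:lower}

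We return to the position \eqref{eq:defK}, in which the origin is a corner of $K$. Set
\begin{equation*}
L(\rho)=2\int\sqrt{(\rho-|z|^2)_+}\,d\nu_K(z).
\end{equation*}
This is the $\mu$-measure of the ball of radius $\sqrt\rho$ around the origin. The corner is the worst possible center.

\begin{lemma}\label{lem:corner}
For every $x\in K\times\R$ and $r>0$ we have $\mu(B(x,r))\ge L(r^2)$.
\end{lemma}

\begin{proof}
Let $x=(y,s)$. Define $T:K\to K$ by flipping those digits which are equal to $1$ in $y$. Then $T$ preserves $\nu_K$. Each coordinate of $T(z)-y$ is given by the same series as the corresponding coordinate of $z$, with some signs changed. Hence $|T(z)-y|\le|z|$, and
\begin{equation*}
\mu(B(x,r))=2\int\sqrt{(r^2-|T(z)-y|^2)_+}\,d\nu_K(z)\ge L(r^2).\qedhere
\end{equation*}
\end{proof}

We will use several \emph{cells}. By a cell we mean a subset of $K$ obtained by fixing some initial digits in each coordinate, and we describe it by its bounding rectangle.

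\begin{lemma}\label{lem:cell}
Let $T$ be a cell, and let $p$ and $q$ be the squared norms of its lower left and upper right corners. For $\rho\ge q$,
\begin{equation*}
2\int_T\sqrt{\rho-|z|^2}\,d\nu_K(z)\ge\nu_K(T)\big(\sqrt{\rho-p}+\sqrt{\rho-q}\big).
\end{equation*}
\end{lemma}

\begin{proof}
Let $c$ be the center of the rectangle and $c+\delta$ its upper right corner. On $T$ we have $p\le|z|^2\le q$. Since $\nu_K|_T$ is symmetric about $c$, the mean of $|z|^2$ over $T$ is at most $|c|^2+|\delta|^2=(p+q)/2$. Now bound the decreasing concave function $x\mapsto\sqrt{\rho-x}$ from below by its chord over $[p,q]$.
\end{proof}

\begin{lemma}\label{lem:balls}
For $0<\rho\le4$ we have $L(\rho)\ge0.859\,\rho$.
\end{lemma}

\begin{proof}
For $\rho\le1$ only the left half $K'$ of $K$ contributes to $L(\rho)$, and self-similarity gives $L(\rho)=L(4\rho)/4$. So we may assume $1\le\rho\le4$.

The set $K'$ is the union of four cells of measure $1/8$, with first coordinate in $[0,\frac1{12}]$ or $[\frac14,\frac13]$ and second coordinate in $[0,\frac16]$ or $[\frac12,\frac23]$. By Lemma \ref{lem:cell}, its contribution to $L(\rho)$ is at least
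\begin{equation*}
F(\rho)=\frac18\sum_{c\in\mathcal P}\sqrt{\rho-\frac c{144}},\qquad\mathcal P=\{0,5,9,20,36,45,65,80\}.
\end{equation*}
In the right half we use the following cells. Note that $T_1\subset T_2\subset T_3$ and $T_4\subset T_5$.
\begin{equation*}
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c}
&\text{rectangle}&\nu_K(T)&p&q\\\hline
T_1&[1,\frac{49}{48}]\times[0,\frac1{24}]&1/32&1&2405/2304\\
T_2&[1,\frac{49}{48}]\times[0,\frac16]&1/16&1&2465/2304\\
T_3&[1,\frac{13}{12}]\times[0,\frac16]&1/8&1&173/144\\
T_4&[1,\frac{49}{48}]\times[\frac12,\frac{13}{24}]&1/32&5/4&3077/2304\\
T_5&[1,\frac{13}{12}]\times[\frac12,\frac23]&1/8&5/4&233/144\\
T_6&[\frac54,\frac43]\times[0,\frac16]&1/8&25/16&65/36
\end{array}
\end{equation*}
For each interval $[\rho',\rho'']$ in the next table, let $U$ be the union of $K'$ and the listed cells, and put
\begin{equation*}
L_U(\rho)=2\int_U\sqrt{\rho-|z|^2}\,d\nu_K(z).
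\end{equation*}
In every row $|z|^2\le\rho'$ on $U$. Therefore $L_U$ is concave on $[\rho',\rho'']$, and $L_U\le L$ there. The column ``cells' part'' is the lower bound from Lemma \ref{lem:cell} for the contribution of the listed cells at $\rho''$.
\begin{equation*}
\renewcommand{\arraystretch}{1.15}
\begin{array}{c|c|c|c|c}
[\rho',\rho'']&\text{cells}&F(\rho'')\ge&\text{cells' part}\ge&0.859\,\rho''\le\\\hline
{[1,\ 1.044]}&\text{none}&0.8979&0&0.8968\\
{[1.044,\ 1.07]}&T_1&0.9125&0.0133&0.9192\\
{[1.07,\ 1.202]}&T_2&0.9830&0.0508&1.0326\\
{[1.202,\ 1.34]}&T_3&1.0515&0.1194&1.1511\\
{[1.34,\ 1.62]}&T_3,T_4&1.1779&0.2149&1.3916\\
{[1.62,\ 1.81]}&T_3,T_5&1.2563&0.3583&1.5548\\
{[1.81,\ 2.25]}&T_3,T_5,T_6&1.4211&0.6791&1.9328
\end{array}
\end{equation*}
In each row the third and fourth columns add up to more than the fifth. Thus $L_U(\rho'')\ge0.859\,\rho''$. The same inequality holds at $\rho'$: in the first row because $F(1)>0.872$, and in the other rows because the sets $U$ increase. By concavity, $L(\rho)\ge0.859\,\rho$ on $[1,2.25]$.

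Finally, $|z|^2\le20/9$ on $K$, so $L$ itself is concave on $[2.25,4]$. Since $L(4)=4L(1)>0.859\cdot4$, the inequality holds on this interval too.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:main}]
Condition \eqref{eq:upper} is \eqref{eq:goal}. Condition \eqref{eq:lower} follows from Lemmas \ref{lem:corner} and \ref{lem:balls}.
\end{proof}

\section{High Dimensions}\label{sec:high}

We now estimate $\nu\times\Leb^m$ on the model space $\Omega\times\R^m$ for large $m$. Both bounds will be expressed through
\begin{equation*}
P(s)=\int e^{-s\,\dd(y,y')^2}\,d\nu(y')=\prod_{j\ge0}\frac{1+e^{-s4^{-j}}}2,\qquad s>0,
\end{equation*}
which does not depend on $y$.

\begin{lemma}\label{lem:tensor}
Suppose that $f,g\ge0$ are bounded Borel functions on $\Omega$, and that $f(y)g(y')\le e^{-s\,\dd(y,y')^2}$ for all $y,y'$. Then $\int f\,d\nu\int g\,d\nu\le P(s)^2$.
\end{lemma}

\begin{proof}
Averaging $f$ and $g$ over the digits with $j\ge N$, and later letting $N\to\infty$, we reduce to the following statement. If $f,g\ge0$ on $\{0,1\}^N$ satisfy
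\begin{equation*}
f(y)g(y')\le\prod_{j<N}q_j^{|y_j-y_j'|}
\end{equation*}
for some $q_j\in(0,1]$, then $\sum f\cdot\sum g\le\prod_{j<N}(1+q_j)^2$.

We argue by induction, the case $N=0$ being trivial. Let $F_i$ and $G_i$ be the sums of $f$ and $g$ over $\{y_0=i\}$. Put $q=q_0$ and $\Pi=\prod_{0<j<N}(1+q_j)^2$. The inductive hypothesis gives
\begin{equation*}
F_iG_i\le\Pi,\qquad F_iG_{1-i}\le q\Pi.
\end{equation*}
The numbers $a=F_0G_0/\Pi$ and $b=F_1G_1/\Pi$ lie in $[0,1]$, and $ab=(F_0G_1)(F_1G_0)/\Pi^2\le q^2$. Hence $a+b\le1+ab\le1+q^2$, and
\begin{equation*}
(F_0+F_1)(G_0+G_1)\le(1+q^2+2q)\Pi.\qedhere
\end{equation*}
\end{proof}

The function $\sqrt s\,P(s)$ is almost constant for large $s$. To make this precise, set
\begin{equation*}
p(s)=\sqrt s\,P(s)\prod_{j\ge1}\big(1+e^{-s4^j}\big).
\end{equation*}
Then $p(4s)=p(s)$. Let $p_*$ and $p^*$ be the minimum and the maximum of $p$. We have
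\begin{equation}\label{eq:P}
\sqrt s\,P(s)\le p^*\quad\text{for all }s,\qquad\liminf_{s\to\infty}\sqrt s\,P(s)\ge p_*.
\end{equation}

\begin{lemma}\label{lem:osc}
We have $\log(p^*/p_*)<0.009$.
\end{lemma}

\begin{proof}
The smooth function $\phi(u)=\log p(e^u)$ has period $T=\log4$. Its derivative is
\begin{equation*}
\phi'(u)=\frac12-\sum_{j\in\Z}\chi(u+jT),\qquad\chi(u)=\frac{e^u}{1+\exp(e^u)}.
\end{equation*}
Let $l\ne0$ be an integer, and put $\gamma_l=2\pi l/T$ and $z=1-i\gamma_l$. The $l$-th Fourier coefficient of $\phi'$ equals
\begin{equation*}
-\frac1T\int_0^\infty\frac{x^{z-1}}{1+e^x}\,dx=-\frac{\Gamma(z)}T\sum_{j\text{ odd}}\big(j^{-z}-(j+1)^{-z}\big),
\end{equation*}
where $j$ runs over positive odd integers. Each term of the last sum has modulus at most $|z|(\frac1j-\frac1{j+1})$, so the sum has modulus at most $|z|\log2=|z|T/2$. Moreover, $|\Gamma(z)|^2=\pi\gamma_l/\sinh(\pi\gamma_l)$. The oscillation of $\phi$ is at most twice the sum of the moduli of its Fourier coefficients with $l\ne0$. Therefore
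\begin{equation*}
\log\frac{p^*}{p_*}\le2\sum_{l\ge1}\bigg(\frac{\pi(1+\gamma_l^2)}{\gamma_l\sinh(\pi\gamma_l)}\bigg)^{1/2}.
\end{equation*}
Here $\gamma_1=4.5323\ldots$ and $\sinh(\pi\gamma_1)>7.6\cdot10^5$, so the first term of the series is less than $0.00444$. Each later term is less than $0.002$ times the preceding one. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high}]
Let $m=n-1$ and $\mu=\nu\times\Leb^m$.

Let $A\subset\Omega\times\R^m$ be compact with $D>0$, and put $f=(2h/D)^m$. For $y,y'\in S$, Lemma \ref{lem:sections} gives
\begin{equation*}
f(y)f(y')\le\Big(\frac{h(y)+h(y')}D\Big)^{2m}\le\Big(1-\frac{\dd(y,y')^2}{D^2}\Big)^m\le e^{-m\,\dd(y,y')^2/D^2}.
\end{equation*}
For other pairs $f(y)f(y')=0$. By \eqref{eq:fubini}, Lemma \ref{lem:tensor} and \eqref{eq:P},
\begin{equation*}
\mu(A)\le\omega_m\Big(\frac D2\Big)^mP\Big(\frac m{D^2}\Big)\le\kappa D^n,\qquad\kappa=\frac{\omega_m}{2^m}\cdot\frac{p^*}{\sqrt m}.
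\end{equation*}

Now take a ball $B$ of radius $r\le1$ whose center projects to $y\in\Omega$. Then
\begin{equation*}
\mu(B)=\omega_mr^mI,\qquad I=\int\Big(1-\frac{\dd(y,y')^2}{r^2}\Big)_+^{m/2}\,d\nu(y').
\end{equation*}
Put $\delta=m^{-1/2}$ and $s=m/(2(1-\delta)r^2)$, so that $s\ge m/2$. Where $\dd^2\le\delta r^2$, the integrand is at least $e^{-s\dd^2}$, because $1-x\ge e^{-x/(1-\delta)}$ on $[0,\delta]$. Where $\dd^2>\delta r^2$, we have $e^{-s\dd^2}\le e^{-\delta m/4}e^{-s\dd^2/2}$. Hence, by \eqref{eq:P},
\begin{equation*}
I\ge P(s)-e^{-\delta m/4}P(s/2)\ge(p_*-o(1))\,r\sqrt{2/m}
\end{equation*}
as $m\to\infty$, uniformly in $r\le1$. Thus \eqref{eq:lower} holds with
\begin{equation*}
\lambda=\frac{\omega_m}{2^m}\cdot\frac{p_*-o(1)}{\sqrt{2m}}.
\end{equation*}

We apply Lemma \ref{lem:embed} with $k=12$, and then Lemma \ref{lem:toset}. The result is a purely $n$-unrectifiable subset of $\R^{n+11}$, of positive and finite measure, whose lower density is almost everywhere at least
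\begin{equation*}
\theta_{12}\,\frac\lambda\kappa=\frac{\theta_{12}}{\sqrt2}\cdot\frac{p_*}{p^*}-o(1).
\end{equation*}
By Lemma \ref{lem:osc}, the main term is at least $\theta_{12}\,e^{-0.009}/\sqrt2>0.7004$. This proves the theorem for all sufficiently large $n$.
\end{proof}

\end{document}
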